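\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\bw}{\mathbf w}
\newcommand{\wt}{\widetilde}

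\begin{document}

\title{The Gumbel law for polynomials in independent random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a polynomial in noncommuting variables and let $X_1,\dots,X_d$ be independent matrices with i.i.d.\ complex entries. We prove that the spectral radius and the rightmost eigenvalue of $p(X_1,\dots,X_d)$ have Gumbel fluctuations, whatever the entry distribution, provided that $p-z$ does not factor at the extremal points $z$ of the limiting spectrum. For the spectral radius we cover every homogeneous polynomial. The results follow from a Poisson limit theorem for Kronecker matrices that depend holomorphically on the spectral parameter. The case $p(x)=x$ is a theorem of Cipolloni, Erd\H os and Xu. For general $p$ no exactly solvable reference ensemble is available, and the result is new already for Ginibre matrices.
\end{abstract}

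\maketitle

\section{Introduction}

\subsection{The main result}
Let $X_1,\dots,X_d$ be independent $n\times n$ matrices whose entries are i.i.d., complex, centred and of variance $1/n$. Cipolloni, Erd\H os and Xu \cite{CEX} proved that the spectral radius and the rightmost eigenvalue of one such matrix obey the Gumbel law, which confirmed a conjecture of Bordenave and Chafa\"\i. We show that this law extends to the algebra generated by the matrices. Let $p$ be a polynomial in $d$ noncommuting variables. We assume a non-factorisation condition, which holds for instance if the top degree part of $p$ is irreducible. Then
\begin{equation}\label{informal}
\rho\big(p(X_1,\dots,X_d)\big)=r_*+\sqrt{\frac{\gamma_n}{4\alpha n}}+\frac{\mathsf G_n}{\sqrt{4\alpha n\gamma_n}},
\end{equation}
where $\mathsf G_n$ is asymptotically standard Gumbel, and $r_*$, $\alpha$ and $\gamma_n\asymp\log n$ depend only on $p$. For the normalised commutator $(X_1X_2-X_2X_1)/\sqrt2$ we find $r_*=1$, $\alpha=2/3$ and $\gamma_n=\log n-2\log\log n-\log3\pi$. The rightmost eigenvalue has an expansion of the same form.

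\subsection{Related universality results}
The Gumbel law was first found in exactly solvable models: the Ginibre ensemble \cite{Rider,CESX}, radial determinantal Coulomb gases \cite{CP} and products of Ginibre matrices \cite{JQ,MM}. The proof in \cite{CEX} compares an i.i.d.\ matrix with the first of these. For independent entries with a variance profile, the spectral radius was located up to $n^{-1/2+\epsilon}$ in \cite{AEK}.

Hermitian polynomials in random matrices have been studied closely since the work of Haagerup and Thorbj\o rnsen \cite{HT}, and bulk local laws are known for many of them \cite{EKN}. In the non-Hermitian case the available results are macroscopic. Eigenvalues at a fixed distance from the limiting spectrum are excluded in \cite{AEKN,BBCC}. Convergence of the empirical spectral distribution was proved for quadratic polynomials in Ginibre matrices in \cite{CGH}, and for general polynomials in Ginibre matrices only recently \cite{Han}. We know of no result on the fluctuations of the extremal eigenvalues, apart from cases that reduce to one matrix or to a product.

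There are two obstacles. The joint eigenvalue density of $p(X)$ is unknown even for Gaussian entries, so there is nothing explicit to compare with. Moreover, the linearisation of $p$ is a block matrix with repeated and vanishing blocks, to which the local laws and the Dyson Brownian motion analysis used in \cite{CEX} do not apply.

\subsection{New ingredients}
We linearise $z-p(X)$ to $M(z)=1-\sum_iX_i\otimes A_i(z)$, where the $A_i(z)$ have a fixed size.

The \emph{first ingredient} is an estimate of $\E|\det M|^2$ for Gaussian $X$ and arbitrary coefficients $A_i$. This second moment was used for a single matrix in \cite{BCG}. In our setting Schur--Weyl duality turns it into a sum of nonnegative terms, which gives sharp asymptotics at distance $\gg n^{-1/2}$ from the edge. Taking direct sums of coefficients, we also get all joint moments.

The \emph{second ingredient} replaces integrability. We integrate over the eigenvector, as was done for Ginibre matrices in \cite{EKS,Fy}. Conditioning on an eigenvalue at $z$ turns out to have two effects. It adds a bounded number of rows and columns, which does not move the other extremal eigenvalues, and it tilts the law by $|\det M(z)|^2$. The family of Gaussian laws tilted by finitely many such factors is therefore closed under conditioning. This gives an approximate form of the Mecke equation, which characterises the Poisson process. Only one-point functions have to be computed.

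The \emph{third ingredient} is a comparison argument that carries its own a priori bounds. That two matching moments suffice at the edge goes back to \cite{CES}; see \cite{TV} for the four moment theorem. The idea that derivatives of Girko's formula are supported where the smallest singular value is small comes from \cite{CEX}. We add cutoffs that count the small squares in which this happens. As a result, no independence of singular values and no lower bound on them is needed for non-Gaussian entries.

\subsection*{Conventions and notations}
Constants $c,C>0$ do not depend on $n$, and $a\asymp b$ means $ca\le b\le Cb$. An event has \emph{very high probability} if its complement has probability $O(n^{-D})$ for every $D$. We write $a\prec b$ if, for every $\epsilon>0$, $|a|\le n^\epsilon b$ with very high probability. The Hilbert--Schmidt norm is $\|\cdot\|_2$, and $e_j(B)$ is the $j$-th elementary symmetric function of the eigenvalues of $B$. We write $\partial=\partial_z$. For a word $u=(u_1,\dots,u_k)$ we put $A_u=A_{u_1}\cdots A_{u_k}$. All Gaussian variables are circularly symmetric complex ones.

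\section{Main results}

\begin{assumption}\label{ass}
The matrices $X_1,\dots,X_d$ are independent. The entries of $X_i$ are independent copies of $n^{-1/2}\chi_i$, where $\E\chi_i=\E\chi_i^2=0$, $\E|\chi_i|^2=1$, and all moments of $\chi_i$ are finite.
\end{assumption}

A \emph{pencil} is a tuple $A(z)=(A_1(z),\dots,A_d(z))$ of $m\times m$ matrices, holomorphic on an open set $U\subset\C$. Its \emph{eigenvalues} are the zeros in $U$, counted with multiplicity, of the determinant of
\[
M(z):=1-\sum_{i=1}^dX_i\otimes A_i(z).
\]
On $m\times m$ matrices define
\[
\cT_{w,z}(W):=\sum_iA_i(w)WA_i(z)^*,\qquad \cT_z:=\cT_{z,z}.
\]
Let $\Lambda(z)$ be the spectral radius of $\cT_z$, and put $\delta(z):=1-\Lambda(z)$.

The tuple $A(z)$ is \emph{irreducible} if it is nonzero and has no nontrivial common invariant subspace. In that case the Perron--Frobenius theorem of \cite{EH} states that $\Lambda(z)$ is a simple eigenvalue of $\cT_z$, with positive definite right and left eigenvectors $R_z$ and $L_z$. It also states that $(1+\cT_z)^{m-1}$ maps nonzero positive semidefinite matrices to positive definite ones. Near such a point $\Lambda$ is real analytic, and we put
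\[
\omega(z):=\frac{\Tr (L_zR_z)^2}{(\Tr L_zR_z)^2},\qquad \alpha(z):=\frac{|\partial\Lambda(z)|^2}{\omega(z)}.
\]

\subsection{Spectral radius and rightmost eigenvalue}
Let $p\in\C\langle x_1,\dots,x_d\rangle$ be nonconstant. For a polynomial $h$ define $\partial_ih$ by $h=h(0)+\sum_i(\partial_ih)x_i$. Let $\cV$ be the finite dimensional span of all $\partial_{i_1}\cdots\partial_{i_k}p$ with $k\ge1$; it contains the constants. The \emph{pencil of $p$} acts on $\cV$ by
\begin{equation}\label{lin}
A_i(z)h:=\partial_ih+\frac{h(0)}{z-p(0)}\,\partial_ip,\qquad z\ne p(0).
\end{equation}
Its eigenvalues are the eigenvalues $\sigma_j\neq p(0)$ of $p(X)=p(X_1,\dots,X_d)$ (Lemma~\ref{lem:lin}). The role of the limiting spectrum is played by the compact set
\[
\mathcal S_p:=\{p(0)\}\cup\{z:\Lambda(z)\ge1\}.
\]
A polynomial is \emph{irreducible} if it is not a product of two nonconstant polynomials.

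\begin{theorem}[Gumbel law]\label{thm:gumbel}
Let $X$ satisfy Assumption~\ref{ass}, and let $\ell(z)=|z|$ or $\ell(z)=\operatorname{Re}z$. Let $\ell_*$ be the maximum of $\ell$ on $\mathcal S_p$ and $\mathcal E$ the set of maximisers. Suppose that $p-z$ is irreducible for every $z\in\mathcal E$. Then there are $\alpha_*>0$ and $\gamma_n\asymp\log n$, depending only on $p$ and $\ell$, such that for all $x\in\mathbb R$
\begin{equation}\label{gumbel}
\lim_{n\to\infty}\P\Big(\max_j\ell(\sigma_j)\le\ell_*+\sqrt{\frac{\gamma_n}{4\alpha_*n}}+\frac{x}{\sqrt{4\alpha_*n\gamma_n}}\Big)=e^{-e^{-x}}.
\end{equation}
If $\mathcal E=\{z_*\}$ and the second derivative of $\ell$ along $\partial\mathcal S_p$ at $z_*$, with respect to arclength, is $-\mathsf k<0$, then $\alpha_*=\alpha(z_*)$ and
\begin{equation}\label{gamma1}
\gamma_n=\tfrac12\big[\log(\alpha_*n)-5\log\log n-\log(2\pi^4\mathsf k^2)\big].
\end{equation}
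\end{theorem}

The hypothesis is automatic if the top degree part of $p$ is irreducible. More generally, Vol\v ci\v c \cite{Vol} proved that $p-z$ is irreducible for all but finitely many $z$, unless $p=f(h)$ with $f$ a univariate polynomial of degree at least two. Apart from such compositions, the hypothesis thus asks only that $\mathcal E$ avoid a finite set.

\begin{theorem}[Homogeneous polynomials]\label{thm:hom}
Let $X$ satisfy Assumption~\ref{ass}. Let $p=\sum_{|u|=k}p_ux_u$ with $\sum|p_u|^2=1$, and suppose that $p$ is not a multiple of a power $h^j$ with $j\ge2$. Let $C_j=(p_{uv})_{|u|=k-j,\,|v|=j}$ be the unfoldings of its coefficient array, and put
\[
\alpha:=\Big(\sum_{j=1}^k\Tr(C_jC_j^*)^2\Big)^{-1},\qquad\gamma_n:=\log(\alpha n)-2\log\log n-\log2\pi .
\]
Then \eqref{gumbel} holds for $\ell(z)=|z|$ with $\ell_*=1$ and $\alpha_*=\alpha$. Moreover, the points
\[
\Big(\sqrt{4\alpha n\gamma_n}\Big[|\sigma_j|-1-\sqrt{\frac{\gamma_n}{4\alpha n}}\Big],\ \arg\sigma_j\Big)
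\]
converge to a Poisson process with intensity $e^{-x}\dd x\,\dd\theta/2\pi$.
\end{theorem}

Since $\rho(h(X)^j)=\rho(h(X))^j$, the spectral radius of every nonconstant homogeneous polynomial is therefore asymptotically Gumbel.

\subsection{Poisson statistics for general pencils}

\begin{assumption}\label{ass:pencil}
The set $\cK\subset U$ is compact and $\Lambda\le1$ on $\cK$. At every point of $\cK_1:=\cK\cap\{\Lambda=1\}$ the tuple $A(z)$ is irreducible and $\partial\Lambda(z)\ne0$. The tuples at two distinct points of $\cK_1$ are not simultaneously similar.
\end{assumption}

Fix a small neighbourhood $\cU$ of $\cK_1$. For $z\in\cK\setminus\cK_1$ put
\begin{equation}\label{lambda}
\lambda_n(z):=\mathbf 1_{\cU}(z)\,\frac{|\partial\Lambda(z)|^2}{\pi\delta(z)}\sqrt{\frac{n}{2\pi\omega(z)}}\;e^{-n\delta(z)^2/2\omega(z)} .
\end{equation}
Let $\varrho_n:=n^{-1/2}/\log n$, and let $\xi(g)$ be the sum of $g$ over the eigenvalues.

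\begin{theorem}[Poisson point process]\label{thm:poisson}
Suppose that Assumptions~\ref{ass} and \ref{ass:pencil} hold. Let $g=g_n\ge0$ be $C^2$ functions with $\|\nabla^jg\|_\infty\le C\varrho_n^{-j}$ for $j=0,1,2$. Suppose that the $\varrho_n$-neighbourhood $B_n$ of $\supp g$ satisfies, for some $c_0>0$,
\[
B_n\subset\cK,\qquad\inf_{B_n}\delta\ge c_0\sqrt{\log n/n},\qquad\int_{B_n}\lambda_n\le C .
\]
Then
\[
\E e^{-\xi(g)}=\exp\Big(-\int(1-e^{-g})\lambda_n\,\dd^2z\Big)+o(1).
\]
\end{theorem}

The theorem is not tied to polynomials. For example, the characteristic roots of the delay equation $\dot v(t)=-v(t)+X_1v(t)+X_2v(t-1)$, other than $-1$, are the eigenvalues of the scalar pencil $(1,e^{-z})/(z+1)$.

\begin{remark}
We do not treat real entries, polynomials that involve the adjoints $X_i^*$, or extremal points at which $p-z$ factors.
\end{remark}

\section{Main technical results}\label{sec:tech}

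In this section and in Sections~\ref{sec:pf1}, \ref{sec:gauss} and \ref{sec:gft} we assume the hypotheses of Theorem~\ref{thm:poisson}. We fix a sufficiently small $\epsilon>0$ and set
\begin{gather*}
G:=M^{-1},\qquad D(w,z):=\det(1-\cT_{w,z}),\qquad\kappa(z):=\Tr\,(1-\cT_z)^{-1}(1),\\
\cL:=\big\{z\in\cK:\ c_0\sqrt{\log n/n}\le\delta(z)\le n^{-1/2}\log n\big\}.
\end{gather*}
Let $\mathcal C:=\cU\cap\{\Lambda=1\}$, which is an analytic curve. For $z\in\cL$ let $z^\circ$ be the nearest point of $\mathcal C$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:transfer}
If $\cU$ is small enough, the following hold.
\begin{itemize}
\item[(a)] On $\cK\setminus\cK_1$ we have $D(z,z)\asymp\delta(z)$ and $\kappa(z)\le C/\delta(z)$. On $\cU$ we have $D(z,z)=\delta(z)D'(z)$ with $D'\asymp1$.
\item[(b)] The function $\wt D(w,z):=D(w,z)/(w-z)$ satisfies $|\wt D|\asymp1$ on $\cU\times\mathcal C$, and $|\wt D(z,z)|=D'(z)|\partial\Lambda(z)|$.
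\item[(c)] For $w,z\in\cL$ we have $|w-z|+n^{-1/2}\le C(\log n)|D(w,z)|$. If $|w-z|\ge n^{-1/2}\log^2n$, then $|D(w,z)|=(1+o(1))|w-z||\wt D(w,z^\circ)|$.
\end{itemize}
\end{lemma}

\subsection{Moments of the determinant}
In the next four propositions the $X_i$ are Gaussian. Their entries have variance $1/n$, and their size is any $n'$ with $n-C\le n'\le n$.

\begin{proposition}\label{prop:det}
Let $A$ be any tuple of $m\times m$ matrices with $\Lambda<1$, and put $D=\det(1-\cT)$. With constants depending only on $m$ and on the bound for $n-n'$,
\begin{align}
\E|\det M|^2&=D^{-1}\Big(1+O\Big(\frac1{n(1-\Lambda)^2}\Big)\Big),\label{det1}\\
\E\,e_{n'm-j}(MM^*)&\le CD^{-1}\frac{(2n\kappa)^j}{j!},\qquad j\ge0.\label{det2}
\end{align}
\end{proposition}

For $\bw=(w_1,\dots,w_k)\in\cL^k$ let $\Theta_\bw:=\prod_a|\det M(w_a)|^2$. Applying \eqref{det1} to the tuple $\bigoplus_aA(w_a)$ gives
\begin{equation}\label{Z}
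\E\Theta_\bw=(1+o(1))\prod_{a,b}D(w_a,w_b)^{-1}.
\end{equation}
Let $\P^\bw_{n'}$ be the Gaussian law tilted by $\Theta_\bw/\E\Theta_\bw$; we allow $k=0$. By \eqref{Z} for the list $(\bw,\bw)$ and Lemma~\ref{lem:transfer}(c), the density of the tilt has $L^2$ norm at most $n^C$. Hence events of very high probability keep this property under $\P^\bw_{n'}$. All estimates below are uniform in $\bw\in\cL^k$ for each fixed $k$.

\subsection{Eigenvalues and pseudospectrum under the tilted laws}

\begin{proposition}\label{prop:one}
Under $\P^\bw_{n'}$ the intensity of the eigenvalues at $z\in\cL$ is at most $(\log n)^C\lambda_n(z)$. Moreover,
\begin{equation}\label{tail}
\P^\bw_{n'}\big(\|G(z)\|_2^2\ge n^{3/2}y\big)\le(\log n)^C\frac{\lambda_n(z)}{ny},\qquad z\in\cL,\quad y\ge n^\epsilon.
\end{equation}
\end{proposition}

Put $r:=n^{-1/2-\epsilon}$. Let $\mathcal Q$ be the family of closed squares of the grid $r\mathbb Z^2$ that meet the $\frac34\varrho_n$-neighbourhood of $\supp g$. Call $Q\in\mathcal Q$ \emph{singular} if $\sup_Q\|G\|_2\ge n^{3/4+3\epsilon}$; this includes every square containing an eigenvalue. Finally, put
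\begin{equation}\label{T}
\eta:=n^{-3/4-5\epsilon},\qquad K(z):=\eta^2\big(M(z)M(z)^*+\eta^2\big)^{-1},\qquad T(z):=\Tr K(z).
\end{equation}

\begin{proposition}\label{prop:pseudo}
Under $\P^\bw_{n'}$ the following hold.
\begin{itemize}
\item[(a)] With very high probability, $\|G(z)\|_2<n^{3/4+3\epsilon}$ for all $z\in\cK$ with $\delta(z)\ge\frac12n^{-1/2}\log n$.
\item[(b)] With probability $1-o(1)$ there are at most $n^{\epsilon/8}$ singular squares, and at most $n^{\epsilon/8}$ eigenvalues in $B_n$.
\item[(c)] Uniformly in $z\in B_n$, we have $T(z)\le\log^2n$ with very high probability.
\end{itemize}
\end{proposition}

\begin{proposition}[Approximate Mecke equation]\label{prop:mecke}
Suppose that $\delta\le\frac34n^{-1/2}\log n$ on $\supp g$. Then, uniformly in $s\in[0,1]$,
\[
\E^\bw_{n'}\big[\xi(g)e^{-s\xi(g)}\big]=\int g(z)e^{-sg(z)}\lambda_n(z)\,\E^{(\bw,z)}_{n'-m}\big[e^{-s\xi(g)}\big]\,\dd^2z+o(1).
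\]
\end{proposition}

\subsection{Comparison}

\begin{theorem}\label{thm:gft}
If $X$ satisfies Assumption~\ref{ass}, then $\E e^{-\xi(g)}-\E^{\mathrm{Gin}}e^{-\xi(g)}\to0$, where $\E^{\mathrm{Gin}}$ refers to Gaussian entries.
\end{theorem}

The four propositions are proved in Section~\ref{sec:gauss}, and Theorem~\ref{thm:gft} in Section~\ref{sec:gft}.

\section{Proofs of Theorems~\ref{thm:gumbel}, \ref{thm:hom} and \ref{thm:poisson}}

\subsection{Proof of Theorem~\ref{thm:poisson}}\label{sec:pf1}
By Theorem~\ref{thm:gft} we may assume that $X$ is Gaussian. The region $\delta\ge\frac12n^{-1/2}\log n$ has $\lambda_n$-mass $o(1)$, and by Proposition~\ref{prop:pseudo}(a) it contains no eigenvalue with very high probability. After multiplying $g$ by a smooth cutoff we may therefore apply Proposition~\ref{prop:mecke}. Define
\[
\phi(s):=\exp\Big(-\int(1-e^{-sg})\lambda_n\Big),\qquad\varepsilon_k(s):=\sup_{\bw\in\cL^k}\big|\E^\bw_{n-km}e^{-s\xi(g)}-\phi(s)\big| .
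\]
We have $\phi'(s)=-\phi(s)\int ge^{-sg}\lambda_n$ and $\varepsilon_k(0)=0$. So Proposition~\ref{prop:mecke} gives, for each fixed $k$,
\[
\varepsilon_k(s)\le C_1\int_0^s\varepsilon_{k+1}(t)\,\dd t+o(1),\qquad C_1:=\sup_n\int g\lambda_n .
\]
Since $\varepsilon_k\le1$, iteration yields $\limsup_n\varepsilon_0(1)\le C_1^k/k!$ for every $k$. \qed

\subsection{Proof of Theorem~\ref{thm:gumbel}}
The norms $\|X_i\|$ are at most $5$ with probability $1-o(1)$ \cite{YBK}. So there is $C_0$ such that, with probability $1-o(1)$, all eigenvalues have modulus at most $C_0$. Enlarge $C_0$ so that $\mathcal S_p\subset\{|z|<C_0\}$, and take $\cK=\{\ell\ge\ell_*,\ |z|\le C_0+2\}$. By Lemma~\ref{lem:lin}, $p(0)\notin\cK$ and $\cK_1=\mathcal E$, and the tuples $A(z)$, $z\in\mathcal E$, are irreducible and pairwise non-similar.

The function $\log\Lambda$ is subharmonic, being the decreasing limit of $k^{-1}\log\sum_{|u|=k}\|A_u(z)\|_2^2$ along $k=2^j$. It is negative on $\{\ell>\ell_*\}$ and vanishes on $\mathcal E$. Hopf's lemma gives $\partial\Lambda\ne0$ on $\mathcal E$. Thus Assumption~\ref{ass:pencil} holds, and $\delta\ge c(\ell-\ell_*)$ on $\cK$. Since $\mathcal C$ is analytic, either $\mathcal E$ is finite, or $\ell(z)=|z|$ and $\mathcal E$ is the whole circle $|z|=\ell_*$.

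Let $s$ be arclength on $\mathcal C$ and $t$ the distance to $\mathcal C$. Then $\delta=2|\partial\Lambda|t\,(1+O(t))$. Hence, on $\cL$,
\begin{equation}\label{normal}
\lambda_n=(1+o(1))\frac{\sqrt{\alpha(s)n}}{(2\pi)^{3/2}\,t}\,e^{-2\alpha(s)nt^2}.
\end{equation}
For $y\asymp\sqrt{\log n/n}$ let $I_n(y)$ be the $\lambda_n$-mass of $\cK\cap\{\ell\ge\ell_*+y\}$. Only $\cL$ contributes to it. We claim that there are $\alpha_*>0$ and $y_n\asymp\sqrt{\log n/n}$ such that
\begin{equation}\label{In}
I_n\Big(y_n+\frac{x}{4\alpha_*ny_n}\Big)\to e^{-x}\quad\text{for all }x\in\mathbb R.
\end{equation}

\emph{The circle.} Integrating \eqref{normal} in $t$ gives
\begin{equation}\label{circle}
I_n(y)=(1+o(1))\int\frac{\sqrt{\alpha(s)n}}{(2\pi)^{3/2}}\,\frac{e^{-2\alpha(s)ny^2}}{4\alpha(s)ny^2}\,\dd s .
\end{equation}
As $ny^2\to\infty$, the integral concentrates where $\alpha$ is close to its minimum $\alpha_*$. So \eqref{In} holds with $y_n$ defined by $I_n(y_n)=1$.

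\emph{Finite $\mathcal E$.} Near a point of $\mathcal E$ we have $\ell=\ell_*-\mathsf c\,s^{2q}(1+O(s))$ on $\mathcal C$, with $\mathsf c>0$ and an integer $q\ge1$. The condition $\ell\ge\ell_*+y$ reads $t\ge(y+\mathsf cs^{2q})(1+O(|s|+y))$. On the part of $\cL$ where it holds, $|s|\le n^{-c}$. Let $\alpha$ be the value at the point, and put $\gamma=4\alpha ny^2$. Integrating \eqref{normal} first in $t$ and then in $s$, we find that the point contributes
\begin{equation}\label{point}
(1+o(1))\frac{2\Gamma(1+\frac1{2q})}{(2\pi)^{3/2}(2\mathsf c)^{1/2q}}\,(\alpha n)^{\frac12-\frac1{4q}}\,\gamma^{-1-\frac1{4q}}e^{-\gamma/2}.
\end{equation}
This is of order one when
\[
4ny^2=\alpha^{-1}\big(1-\tfrac1{2q}\big)\log n-\alpha^{-1}\big(2+\tfrac1{2q}\big)\log\log n+O(1).
\]
Only the points for which the right side is largest, up to $O(1)$, matter. They share both coefficients. These coefficients add up to $3/\alpha$, so the points also share the value $\alpha=:\alpha_*$. This proves \eqref{In}. For a single point with $q=1$ and $\mathsf c=\mathsf k/2$, setting \eqref{point} equal to one gives \eqref{gamma1}.

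Now put $\gamma_n=4\alpha_*ny_n^2$ and $y=y_n+x/(4\alpha_*ny_n)$. Let $\mathsf N$ be the number of eigenvalues in $\{\ell>\ell_*+y,\ |z|\le C_0\}$. Choose smooth functions $0\le g^-\le g^+\le1$ that bound the indicator of this set from below and above, and agree with it outside the $\varrho_n$-neighbourhood of its boundary. For every $b>0$,
\[
\E e^{-b\xi(g^+)}-e^{-b}\le\P(\mathsf N=0)\le\E e^{-b\xi(g^-)}.
\]
Since $ny_n\varrho_n\to0$, Theorem~\ref{thm:poisson} and \eqref{In} show that both expectations tend to $\exp(-(1-e^{-b})e^{-x})$. Letting $b\to\infty$ proves \eqref{gumbel}. \qed

\subsection{Proof of Theorem~\ref{thm:hom}}
Suppose that $p-z$ factors for one $z\ne0$. By scaling it then factors for all $z\neq0$. The theorem of \cite{Vol} quoted above gives $p=f(h)$ with $\deg f\ge2$, and comparing top degree parts shows that $p$ is a multiple of a power. This is excluded, so $p-z$ is irreducible for all $z\ne0$.

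The space $\cV=\bigoplus_{j<k}\cV_j$ is graded by degree, and $A_i(z)$ lowers the degree by one modulo $k$. A diagonal similarity turns $A(z)$ into $z^{-1/k}A(1)$. Give $\cV$ the $\ell^2$ inner product of the coefficients. For $|z|=1$ we have $\sum_iA_i^*A_i=1$. Hence $\Lambda(z)=|z|^{-2/k}$, and $L_z=1$ on the unit circle. There the right eigenvector is block diagonal, with block $C_jC_j^*$ on $\cV_{k-j}$ for $1\le j\le k$, and each block has trace one. Thus $\omega=k^{-2}\sum_j\Tr(C_jC_j^*)^2$ and $|\partial\Lambda|=1/k$, so $\alpha(z)=\alpha$.

Formula \eqref{circle} becomes $I_n(y)=(1+o(1))\sqrt{\alpha n/2\pi}\,\gamma^{-1}e^{-\gamma/2}$ with $\gamma=4\alpha ny^2$. This gives the stated $\gamma_n$. In the rescaled coordinates $(x,\theta)$, the measure $\lambda_n\dd^2z$ converges to $e^{-x}\dd x\,\dd\theta/2\pi$ by \eqref{normal}. Theorem~\ref{thm:poisson} then gives the convergence of the Laplace functionals. \qed

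\section{Proofs for Gaussian matrices}\label{sec:gauss}

\subsection{Proof of Proposition~\ref{prop:det}}
Write $\det M=\sum_k(-1)^kt_k$ with $t_k=\Tr\wedge^k(\sum_iX_i\otimes A_i)$. The $t_k$ are homogeneous of different degrees, hence orthogonal. For $\pi\in S_k$ let $P_\pi$ be the permutation of tensor factors. For a word $u$ of length $k$ put $f_u(\pi)=\Tr(P_\pi\,A_{u_1}\otimes\dots\otimes A_{u_k})$. Wick's formula gives
\[
\E|t_k|^2=\frac1{k!}\sum_u\sum_{\pi,\pi'}W(\pi^{-1}\pi')f_u(\pi)\overline{f_u(\pi')},\qquad W(\pi):=n^{-k}\operatorname{sgn}(\pi)\,(n')^{\#\mathrm{cycles}(\pi)} .
\]
By the content formula \cite{Jucys}, convolution with $W$ acts on the isotypic component of a Young diagram $\mu$ as the scalar
\[
w_\mu=\prod_{(a,b)\in\mu}\frac{n'+a-b}{n},
\]
where $a$ is the row and $b$ the column of a box. By Schur--Weyl duality, $f_u$ involves only diagrams with at most $m$ rows. For these, $w_\mu=0$ if the first row is longer than $n'$. Otherwise all factors are positive, and at most $m^2$ of them exceed one. Hence $\max(0,1-Ck^2/n)\le w_\mu\le1+C/n$. So $\E|t_k|^2$ lies between the same multiples of
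\[
h_k:=\frac1{k!}\sum_{u,\pi}|f_u(\pi)|^2=\Tr\operatorname{Sym}^k\cT .
\]
Now $\sum_kh_ks^k=\det(1-s\cT)^{-1}$. Differentiating twice at $s=1$ gives $\sum k^2h_k\le CD^{-1}(1-\Lambda)^{-2}$. This proves \eqref{det1}, and also the bound $\E|\det M|^2\le C/D$.

For \eqref{det2}, enlarge the tuple by the $m^2$ matrix units multiplied by $\sqrt v$, where $v=1/2\kappa$, and attach new independent Gaussian matrices to them. This replaces $M$ by $M+\sqrt vZ$, where $Z$ has i.i.d.\ Gaussian entries of variance $1/n$. It replaces $\cT$ by the rank one perturbation $\cT_v=\cT+v\Tr(\cdot)1$. We have $\det(1-\cT_{v'})=D(1-v'\kappa)>0$ for $0\le v'\le v$. The spectral radius of a positive map is one of its eigenvalues, so by continuity that of $\cT_v$ is less than one. Therefore $\E|\det(M+\sqrt vZ)|^2\le C/D$. On the other hand, the singular value decomposition of $M$ gives
\[
\E_Z|\det(M+\sqrt vZ)|^2=\sum_jj!\,(v/n)^je_{n'm-j}(MM^*).
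\]
All terms are nonnegative, and \eqref{det2} follows. \qed

\subsection{Integration over the eigenvector}
We write the formulas for $n'=n$. Size $n'$ with variance $1/n$ is the normalised model of size $n'$ for the pencil $\sqrt{n'/n}\,A$. This changes the matrix $\Sigma$ below by $O(1/n)$, which all error terms absorb.

Identify $\C^n\otimes\C^m$ with the $m\times n$ matrices, so that $(X\otimes A)V=AVX^T$. For $\tau\ge0$ let $\zeta_\tau$ be an independent $m\times n$ matrix of i.i.d.\ Gaussians of variance $\tau/n$. Let $\|V\|_2=1$, and put
\[
R:=VV^*,\qquad\Sigma:=\tau+\cT_z(R),\qquad\cI:=\Tr\Sigma^{-1}R-\log\det\Sigma^{-1}R-m\ge0 .
\]
The columns of $\sum_iA_i(z)VX_i^T+\zeta_\tau$ are independent with covariance $\Sigma/n$. So the density of $M(z)V-\zeta_\tau$ at zero is
\[
(n/\pi)^{nm}(\det\Sigma)^{-n}e^{-n\Tr\Sigma^{-1}R}.
\]
We integrate this over $V$ in projective space, whose volume is $\pi^{nm-1}/\Gamma(nm)$. Let $\dd'R$ be $m^{-1/2}$ times the Hilbert--Schmidt surface measure on $\{R>0,\ \Tr R=1\}$. For uniform $V$, the matrix $R$ has the fixed trace Wishart law
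\[
\frac{\Gamma(nm)(\det R)^{n-m}}{(2\pi)^{m(m-1)/2}\prod_{j=0}^{m-1}\Gamma(n-j)}\,\dd'R .
\]
By Stirling's formula, the resulting measure on $R$ is
\begin{equation}\label{nu}
\nu_{z,\tau}(\dd R)=c_n\,e^{-n\cI}(\det R)^{-m}\,\dd'R,\qquad c_n=\frac{1+o(1)}\pi\Big(\frac n{2\pi}\Big)^{m^2/2}.
\end{equation}
Let $\E_{z,\tau,R}$ be the expectation conditioned on $M(z)V=\zeta_\tau$, where $V=(R^{1/2},0)$. Put
\[
\mathbb I_{z,\tau}[H]:=\int\E_{z,\tau,R}[H]\,\nu_{z,\tau}(\dd R).
\]

\begin{lemma}\label{lem:KR}
Let $H\ge0$ be invariant under simultaneous unitary conjugation of the $X_i$. For any tuple $A(z)$ and any $F\ge0$,
\begin{equation}\label{soft}
\E\big[F(\|G(z)\zeta_1\|_2^{-2})H\big]=\pi\int_0^\infty F(\tau)\,\mathbb I_{z,\tau}\big[|\det M(z)|^2H\big]\frac{\dd\tau}\tau .
\end{equation}
The eigenvalues in $\cU$ are almost surely simple. If $H$ also depends on a point of $\cU$, then
\begin{equation}\label{hard}
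\E\sum_{\sigma\in\cU}H(\sigma)=\int_\cU\mathbb I_{z,0}\big[|(\det M)'(z)|^2H(z)\big]\,\dd^2z .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi_\tau$ be the density of $\zeta_\tau$. Given $X$, the vector $G\zeta_1$ has density $|\det M|^2\varphi_1(M\,\cdot)$. Write its value as $\tau^{-1/2}V$ with $\|V\|_2=1$, and use $\varphi_1(\tau^{-1/2}MV)=\tau^{nm}\varphi_\tau(MV)$. Polar coordinates and unitary invariance give \eqref{soft}.

For \eqref{hard} we first show that, almost surely, every null vector $V$ of $M(z)$, $z\in\cU$, has rank $m$. Suppose that its column space $\cW\subset\C^m$ has dimension $j<m$. The equation $V=\sum A_iVX_i^T$ forces $\cW\subset\sum_iA_i\cW$, and the inclusion is strict by irreducibility. The equation therefore imposes at least $n(j+1)$ independent linear conditions on $X$. The pairs $(z,[V])$ of rank $j$ form a family of dimension $j(n+m-j)<n(j+1)$, so such $X$ form a null set.

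For $V$ of rank $m$, the Gaussian vector $M(z)V$ is nondegenerate. We apply the Kac--Rice formula \cite[Chapter~6]{AW}, that is, the area formula on the manifold $\{(z,[V],X):M(z)V=0\}$. The real Jacobian in $(z,[V])$ is
\[
\big|\det\big(M'(z)V,\ M(z)|_{V^\perp}\big)\big|^2=|(\det M)'(z)|^2 .
\]
By Sard's theorem it is almost surely nonzero at all solutions. This proves simplicity and \eqref{hard}.
\end{proof}

Call $R$ \emph{typical} if $n\cI\le\log^3n$.

\begin{lemma}\label{lem:laplace}
\begin{itemize}
\item[(a)] For any tuple with $\Lambda<1$ and any $\tau>0$, we have $\nu_{z,\tau}(1)\le n^C\tau^{-m^2}$. If $\tau\le1/2\kappa$, this bound may be multiplied by $e^{-cn/\kappa^2}$.
\item[(b)] Let $z\in\cL$ and $0\le\tau\le n^{-1/2-\epsilon/2}$. Then $\|R^{-1}\|+\|\Sigma^{-1}\|\le Ce^{C\cI}$. For every fixed $C$, the integral of $e^{C\cI}$ over atypical $R$ is at most $e^{-c\log^3n}$. For typical $R$ we have $\Sigma^{-1}R=1+O(n^{-1/2}\log^2n)$. Finally,
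\begin{equation}\label{mass}
\nu_{z,\tau}(1)=\frac{1+o(1)}{\pi D'(z)}\sqrt{\frac n{2\pi\omega(z)}}\;e^{-n\delta(z)^2/2\omega(z)} .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Each eigenvalue $x$ of $\Sigma^{-1}R$ satisfies $x-1-\log x\le\cI$. Hence
\begin{equation}\label{RS}
e^{-\cI-1}\Sigma\le R\le2(\cI+1)\Sigma .
\end{equation}

(a) By \eqref{RS}, $(\det R)^{-m}\le(e^{\cI+1}/\tau)^{m^2}$, which gives the first bound. For the second, let $L=\sum_{j\ge0}(\cT^*)^j(1)$. Then $\Tr L=\kappa$ and $\cT^*L=L-1$. If $\tau\le1/2\kappa$, then
\[
\Tr L\Sigma=\Tr LR-1+\tau\kappa\le\Big(1-\frac1{2\kappa}\Big)\Tr LR .
\]
So $\Sigma^{-1}R$ has an eigenvalue at least $1+1/2\kappa$, and $\cI\ge c\kappa^{-2}$.

(b) By \eqref{RS}, $\cT_z(R)\le e^{\cI+1}R$. Iterating and using irreducibility, we get
\[
c\le(1+\cT_z)^{m-1}(R)\le Ce^{m\cI}R .
\]
Together with \eqref{RS} and \eqref{nu}, this proves all claims but \eqref{mass}.

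On typical $R$, replacing $\tau$ by zero changes $n\cI$ by $O(\tau n^{1/2}\log^2n)=o(1)$. So we may take $\tau=0$. Then $\cI$ is a function on rays of positive matrices, and $(\det R)^{-m}\dd'R$ is the $GL_m$-invariant measure on these rays. The total mass is therefore unchanged by a similarity of the tuple. We may thus assume $\cT_z(1)=\Lambda\cdot1$. Normalise $\Tr L_z=1$, so that $\omega=\|L_z\|_2^2$.

Write $R=(1+W)/m$ with $W\perp1$. The map $\Lambda-\cT_z$ is a bijection from $1^\perp$ to $L_z^\perp$ with bounded inverse. It is the projection onto $L_z^\perp$ along $1$, which has determinant $\sqrt m\|L_z\|_2$, followed by the restriction of $\Lambda-\cT_z$ to $L_z^\perp$, which has determinant $(1+o(1))D'$. For typical $R$ it follows that $W=O(n^{-1/2}\log^2n)$ and
\[
n\cI=\frac n2\big\|\delta\cdot1+(\Lambda-\cT_z)W\big\|_2^2+o(1),\qquad(\det R)^{-m}\dd'R=(1+o(1))\sqrt m\,\dd W .
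\]
The distance from $\delta\cdot1$ to $L_z^\perp$ is $\delta/\sqrt\omega$. The Gaussian integral over the $m^2-1$ real coordinates of $W$ now gives \eqref{mass}.
\end{proof}

\subsection{Bordered determinants}

\begin{lemma}\label{lem:border}
Let $Y$ have law $\P^\bw_{n'}$, and let $\mathbf M=\bigoplus_aM_Y(w_a)$, where $M_Y$ is the pencil evaluated at $Y$. Let $B$ be a random matrix of fixed size $N_0$, and let $\beta,\gamma$ be random matrices such that $B,\beta,\gamma,Y$ are independent. Assume the following.
\begin{itemize}
\item The rows of $\beta$ are images of one standard Gaussian vector under linear maps of norm at most $Cn^{-1/2}$.
\item The same holds for the columns of $\gamma$, with norm at most $y_ln^{-1/2}$ for the $l$-th column.
\item The $l$-th column of $B$ has $L^{2N_0}$ norm at most $x_l$.
\end{itemize}
Then $\Upsilon:=\det(B-\beta\mathbf M^{-1}\gamma)$ satisfies $\|\Upsilon\|_{L^2}\le C\prod_l(x_l+n^{-1/4}y_l)$. If all $x_l,y_l$ are bounded, then $\|\Upsilon-\det B\|_{L^2}\le Cn^{-1/4}$.
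\end{lemma}

\begin{proof}
The determinant $\Upsilon$ is a signed sum of products of a minor of $\beta\mathbf M^{-1}\gamma$ and the complementary minor of $B$. A minor of order $j$ with column set $J$ is a matrix element of $\wedge^j\mathbf M^{-1}$ between wedge products of Gaussian vectors. By Wick's formula, its mean square over $\beta,\gamma$ is at most
\[
Cn^{-2j}\|\wedge^j\mathbf M^{-1}\|_2^2\prod_{l\in J}y_l^2 .
\]
If $N$ is the size of $\mathbf M$, then $|\det\mathbf M|^2\|\wedge^j\mathbf M^{-1}\|_2^2=e_{N-j}(\mathbf M\mathbf M^*)$. The tuple $\bigoplus A(w_a)$ has $\kappa\le C\sqrt n$. So Proposition~\ref{prop:det} gives $\E^\bw_{n'}\|\wedge^j\mathbf M^{-1}\|_2^2\le Cn^{3j/2}$, and both claims follow.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:one}}\label{sec:palm}
Separate the first $m$ coordinates:
\[
X_i=\begin{pmatrix}\mathsf a_i&\mathsf b_i\\ \mathsf c_i&Y_i\end{pmatrix},\qquad\zeta_\tau=(\zeta',\zeta'').
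\]
The conditioning in $\E_{z,\tau,R}$ reads
\[
\sum_iA_i(z)R^{1/2}\mathsf a_i^T+\zeta'=R^{1/2},\qquad\sum_iA_i(z)R^{1/2}\mathsf c_i^T+\zeta''=0 .
\]
Thus $(\mathsf a,\zeta')$, $\mathsf b$, $(\mathsf c,\zeta'')$ and $Y$ remain independent and Gaussian. The laws of $\mathsf b$ and $Y$ are unchanged, and the other covariances decrease. The only nonzero means are
\begin{equation}\label{means}
\E\mathsf a_i^T=R^{1/2}A_i(z)^*\Sigma^{-1}R^{1/2},\qquad\E\zeta'=\tau\Sigma^{-1}R^{1/2}.
\end{equation}

Choose an orthonormal basis of $\C^m\otimes\C^m$ whose first vector is $V$. The first column of $M(w)$ is then
\[
M(w)V=\zeta_\tau+(w-z)\frac{M(w)-M(z)}{w-z}V .
\]
Let $\wt M(w)$ be $M(w)$ with its first column replaced by $(w-z)^{-1}(M(w)-M(z))V$; this is holomorphic in $w$. Let $M^\zeta(w)$ be $M(w)$ with its first column replaced by $\zeta_\tau$. Then
\begin{equation}\label{deflate}
\det M(w)=(w-z)\det\wt M(w)+\det M^\zeta(w).
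\end{equation}
Both new matrices are borderings of $M_Y(w)$. By Schur's formula, a product of their determinants over $w=w_1,\dots,w_k,z$ has squared modulus $\Theta_{(\bw,z)}(Y)|\Upsilon|^2$, with $\Upsilon$ as in Lemma~\ref{lem:border}.

For typical $R$ all $x_l,y_l$ are bounded. For a column $\zeta_\tau$ we may take $y_l=\sqrt\tau$ and $x_l=C(\tau+\sqrt{\tau/n})$. For atypical $R$ the same holds with an extra factor $e^{C\cI}$. By Lemma~\ref{lem:laplace}(b), atypical $R$ then contribute negligibly, since $\lambda_n\ge e^{-C\log^2n}$ on $\cL$. We shall also use the following consequence of \eqref{Z}:
\begin{equation}\label{ratio}
\frac{\E\Theta_{(\bw,z)}(Y)}{\E\Theta_\bw(X)}=\frac{1+o(1)}{D'(z)\delta(z)\prod_a|D(w_a,z)|^2}.
\end{equation}

\emph{The intensity.} Let $\tau=0$ and let $R$ be typical. By \eqref{deflate},
\[
|(\det M)'(z)|^2\,\Theta_\bw(X)=\Theta_{(\bw,z)}(Y)\,|\Upsilon|^2\prod_a|w_a-z|^2,
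\]
where $\Upsilon$ belongs to the matrices $\wt M(w)$. Let $B(w)$ and $\wt B(w)$ be the upper left $m^2\times m^2$ corners of $M(w)$ and $\wt M(w)$. Then $\det\wt B(w)=\det B(w)/(w-z)$.

If $\mathsf a$ is replaced by its mean \eqref{means}, the substitution $W\mapsto WR^{1/2}$ turns $B(w)$ into the map $W\mapsto W-\cT_{w,z}(W)\Sigma^{-1}R$. Therefore $\det B(w)=D(w,z^\circ)+O(n^{-1/2}\log^2n)$. This holds uniformly for $w$ in a fixed neighbourhood of $\cK_1$, in every $L^j$ norm. Cauchy's formula gives, in the same sense,
\begin{equation}\label{corner}
\det\wt B(w)=\wt D(w,z^\circ)+O(n^{-1/2}\log^2n).
\end{equation}
By Lemma~\ref{lem:border} and Lemma~\ref{lem:transfer}(b), we conclude that
\[
\Upsilon=(1+o(1))\,\wt D(z,z^\circ)\prod_a\wt D(w_a,z^\circ)\quad\text{in }L^2,
\]
when $Y$ has law $\P^{(\bw,z)}_{n'-m}$.

Let $\wt\E_z$ be the following expectation. Draw $R$ from $\nu_{z,0}$, restricted to typical $R$ and normalised. Draw $(\mathsf a,\mathsf b,\mathsf c)$ from the conditioned Gaussian law. Independently, draw $Y$ from $\P^{(\bw,z)}_{n'-m}$. Combining \eqref{hard}, \eqref{mass} and \eqref{ratio}, we obtain for invariant $0\le H\le1$ and $f\ge0$ supported in $\cL$ that
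\begin{equation}\label{palm}
\E^\bw_{n'}\sum_\sigma f(\sigma)H(\sigma)=\int f(z)\lambda_n(z)\Big[\prod_a\frac{|w_a-z|^2|\wt D(w_a,z^\circ)|^2}{|D(w_a,z)|^2}\Big]\big(\wt\E_zH(z)+o(1)\big)\,\dd^2z,
\end{equation}
up to the contribution of atypical $R$, which is $o(1)\int f\lambda_n$. The product is at most $(\log n)^C$ by Lemma~\ref{lem:transfer}(c). Taking $H=1$ proves the first claim.

\emph{The tail.} Given $X$, the variable $n\|G\zeta_1\|_2^2/\|G\|_2^2$ is a convex combination of standard exponential variables. The Paley--Zygmund and Markov inequalities give
\begin{equation}\label{PZ}
\P\big(\tfrac14\le n\|G\zeta_1\|_2^2/\|G\|_2^2\le8\ \big|\ X\big)\ge\tfrac1{10}.
\end{equation}
So the left side of \eqref{tail} is at most ten times the probability that $\|G\zeta_1\|_2^{-2}\le\tau_0:=4n^{-1/2}/y$. We compute this probability from \eqref{soft}, with $H=\Theta_\bw/\E\Theta_\bw$.

Expand $\det M(z)\prod_a\det M(w_a)$ by \eqref{deflate}, and note that $\det M(z)=\det M^\zeta(z)$. For $\tau\le\tau_0$, each column $\zeta_\tau$ contributes a factor $C\sqrt\tau\,n^{-1/4}\le Cn^{-1/2}$ in Lemma~\ref{lem:border}. Hence, by \eqref{mass}, \eqref{ratio} and Lemma~\ref{lem:transfer}(c),
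\[
\mathbb I_{z,\tau}\big[|\det M(z)|^2H\big]\le C\lambda_n(z)\,\tau n^{-1/2}\prod_a\frac{(|w_a-z|+n^{-1/2})^2}{|D(w_a,z)|^2}\le(\log n)^C\lambda_n(z)\,\tau n^{-1/2}.
\]
Integrating against $\dd\tau/\tau$ over $[0,\tau_0]$ gives \eqref{tail}. \qed

\subsection{Proof of Proposition~\ref{prop:pseudo}}
Put $\mathsf g=n^{3/4+3\epsilon}$. For (a) and (c) it suffices to treat the untilted law.

(a) Fix $z$ and $s\in[0,1]$, and let $M_s$, $G_s$ correspond to the tuple $sA(z)$. For this tuple $\kappa\le C\sqrt n/\log n$ and $\E|\det M_s|^2\le n^C$. Let $J=[n/32\mathsf g^2,\,16n/\mathsf g^2]$. We use \eqref{PZ}, the Cauchy--Schwarz inequality, \eqref{soft} with $H=|\det M_s|^{-2}$, and Lemma~\ref{lem:laplace}(a). They give
\[
\P\big(\mathsf g/2\le\|G_s\|_2\le2\mathsf g\big)\le10\,\big(\E|\det M_s|^2\big)^{1/2}\Big(\pi\int_J\nu_{z,\tau}(1)\frac{\dd\tau}\tau\Big)^{1/2}\le n^Ce^{-c\log^2n}.
\]
On the event $\max_i\|X_i\|\le n$, the resolvent $G_s(z)$ is $n^C$-Lipschitz in $(s,z)$ wherever $\|G_s\|_2\le2\mathsf g$. A union bound over a fine net shows that, with very high probability, $\|G_s(z)\|_2$ never equals $\mathsf g$. Since $\|G_0\|_2<\mathsf g$, continuity in $s$ proves (a).

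(b) The bound on the eigenvalues follows from (a), Proposition~\ref{prop:one} and Markov's inequality. Let $3Q$ be the square concentric with $Q$ and of triple side; it lies in $B_n$. By (a) we need only consider squares with $3Q\subset\cL$.

If $3Q$ contains no eigenvalue, then $(\|G\|_2-\mathsf g/2)_+$ is subharmonic on $3Q$. If $Q$ is moreover singular, the mean value inequality gives $\int_{3Q}(\|G\|_2-\mathsf g/2)_+\ge cr^2\mathsf g$. By \eqref{tail},
\[
\E^\bw_{n'}\big(\|G(z)\|_2-\mathsf g/2\big)_+\le(\log n)^C\mathsf g\,n^{-1-6\epsilon}\lambda_n(z).
\]
Since $r^2=n^{-1-2\epsilon}$, we get in all cases $\P^\bw_{n'}(Q\text{ is singular})\le(\log n)^C\int_{3Q}\lambda_n$. Summing over $Q$ proves (b).

(c) Since $\kappa\le C\sqrt n$, summing \eqref{det2} over $j$ gives
\[
\E\det(MM^*+2\eta^2)\le CD^{-1}e^{4n\kappa\eta^2}\le n^C .
\]
Next, $\det(MM^*+\eta^2)^{-1}=\E\big[|\det M|^{-2}e^{-n\eta^2\|G\zeta_1\|_2^2}\,\big|\,X\big]$. So \eqref{soft} and Lemma~\ref{lem:laplace}(a) give
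\[
\E\det(MM^*+\eta^2)^{-1}\le n^C\int_0^\infty e^{-n\eta^2/\tau}\tau^{-m^2-1}\,\dd\tau\le n^{C'}.
\]
The ratio of the two determinants is $\det(1+K)\ge e^{T/2}$. By Cauchy--Schwarz, $\E e^{T/4}\le n^C$, and (c) follows. \qed

\subsection{Proof of Proposition~\ref{prop:mecke}}
Apply \eqref{palm} with $f=ge^{-sg}$ and $H(z)=e^{-s(\xi(g)-g(z))}$. We have $\lambda_n\le n^{1-c}$ on $\cL$. So the points within distance $n^{-1/2}\log^2n$ of some $w_a$ contribute $o(1)$. For the other points the product in \eqref{palm} is $1+o(1)$, by Lemma~\ref{lem:transfer}(c).

Under $\wt\E_z$, the quantity $\xi(g)-g(z)$ is the sum of $g$ over the zeros of $\det\wt M$. It remains to show that it differs by $o(1)$, in probability, from the sum over the zeros of $\det M_Y$. Let $\beta(w),\gamma(w)$ be the off-diagonal blocks of $\wt M(w)$. Then
\[
\det\wt M(w)=\det M_Y(w)\,\det\wt B(w)\,\det\big(1-\wt B(w)^{-1}\beta(w)G_Y(w)\gamma(w)\big).
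\]
By \eqref{corner}, with probability $1-o(1)$ the matrix $\wt B(w)^{-1}$ is bounded on $\cL$. The blocks $\beta,\gamma$ are Gaussian and independent of each other and of $Y$. Hence $\|\beta G_Y\gamma\|\prec\|G_Y\|_2/n$. By a net argument, $\|\beta G_Y\gamma\|\le n^{-1/4+4\epsilon}$ simultaneously on all squares that are not singular for $Y$.

Consider the connected components of the union of the singular squares that meet $\supp g$. By Proposition~\ref{prop:pseudo}(b) each has diameter $O(n^{\epsilon/8}r)$, and is therefore surrounded by non-singular squares of $\mathcal Q$. By Rouch\'e's theorem, $\det\wt M$ and $\det M_Y$ have equally many zeros in each component. Neither has a zero elsewhere in $\supp g$. There are at most $n^{\epsilon/8}$ such zeros, and $g$ varies by $O(n^{\epsilon/8}r/\varrho_n)$ on a component. The two sums thus differ by $O(n^{-3\epsilon/4}\log n)$. \qed

\section{Proof of the comparison: Theorem~\ref{thm:gft}}\label{sec:gft}

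In this section $C$ in $n^{C\epsilon}$ is an absolute constant. We work on the event $\max_i\|X_i\|\le n$, which has very high probability for all ensembles that occur. Define the Hermitisation and its resolvent by
\[
\cH(z):=\begin{pmatrix}0&M(z)\\M(z)^*&0\end{pmatrix},\qquad\cG(z):=(\cH(z)-\ii\eta)^{-1}.
\]
Then $\cG$ and $T$ are $n^3$-Lipschitz in $z$. Let $\mathcal N_Q$ be an $n^{-4}$-net of $Q$. We choose the nets so that their union $\mathcal N$ has $O(n^8)$ points.

\subsection{A smooth count of the eigenvalues}
Let $\psi(t)=\int\max(t,c)\,\varphi(c)\,\dd c$, where $\varphi$ is a smooth even probability density supported in $[-1,1]$. With $s_j(z)$ the singular values of $M(z)$, put
\[
\Phi(z):=\sum_j\big[\log\eta+\psi(\log(s_j/\eta))\big],\qquad\wt\xi(g):=\frac1{2\pi}\int\Phi\,\Delta g\,\dd^2z .
\]
We use three properties of $\Phi$.

First, $\Phi$ is subharmonic. Indeed, with $N=nm$ it is an average of the subharmonic functions
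\[
\sum_j\max(\log s_j,c)=\max_k\big[\log\|\wedge^kM\|+(N-k)c\big].
\]
So $\wt\xi$ is integration against a positive measure.

Second, $\Phi=\log|\det M|$ wherever $T<1/10$, because all $s_j$ exceed $e\eta$ there.

Third,
\begin{equation}\label{Phi}
\Phi=\tfrac12\log\det(MM^*+\eta^2)+\Tr\Psi(K),\qquad\Psi(x):=\psi\big(\tfrac12\log\tfrac{1-x}x\big)+\tfrac12\log x .
\end{equation}
The function $\Psi$ is smooth on $[0,1]$, and we extend it to an element of $C_c^\infty(\mathbb R)$.

Let $0\le g^+\le1$ equal one on the $\varrho_n/4$-neighbourhood of $\supp g$, vanish outside its $\varrho_n/2$-neighbourhood, and satisfy the same derivative bounds as $g$. Put $J=\lceil30/\epsilon\rceil$ and $\theta(x)=x/(1+x)$, and define
\begin{gather*}
\Xi_Q:=\sum_{z\in\mathcal N_Q}(n^{2\epsilon}T(z))^J,\qquad\cA:=\cA_1+\cA_2+\cA_3,\\
\cA_1:=\sum_{z\in\mathcal N}(n^{-\epsilon}T(z))^J,\qquad\cA_2:=n^{-\epsilon/2}\sum_{Q\in\mathcal Q}\theta(\Xi_Q),\qquad\cA_3:=n^{-\epsilon/4}\wt\xi(g^+).
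\end{gather*}
Call $Q$ \emph{bad} if $\Xi_Q>1$. On a square that is not bad, $T\le n^{-2\epsilon}+n^{-1}<1/10$.

\begin{lemma}\label{lem:count}
If $\cA\le2$, then $\xi(g)-\wt\xi(g)=O(n^{-\epsilon/4}\log n)$. For Gaussian $X$ we have $\cA\to0$ in probability.
\end{lemma}

\begin{proof}
If $\cA_2\le2$, there are at most $4n^{\epsilon/2}$ bad squares. The components of their union have diameter $O(n^{-1/2-\epsilon/2})=o(\varrho_n)$. Near every square that is not bad, $\Phi=\log|\det M|$ is harmonic. So the measure $\Delta\Phi/2\pi$ and the eigenvalue counting measure are both carried by the bad squares. By Green's formula they give the same mass to each component that meets $\supp g^+$. The components that meet $\supp g$ have total mass at most $\wt\xi(g^+)\le2n^{\epsilon/4}$, and $g$ varies by $O(n^{-\epsilon/2}\log n)$ on each. This proves the first claim.

Now let $X$ be Gaussian. Proposition~\ref{prop:pseudo}(c) gives $\cA_1\to0$. On a non-singular square $T\le\eta^2\|G\|_2^2\le n^{-4\epsilon}$, so these squares contribute $o(1)$ to $\sum\Xi_Q$. Proposition~\ref{prop:pseudo}(b) then gives $\cA_2\to0$. By the equality of masses just shown, $\wt\xi(g^+)$ is at most the number of eigenvalues in $B_n$. Hence $\cA_3\to0$ as well.
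\end{proof}

\subsection{Entrywise bounds}
View $\cH$ and $\cG$ as $n\times n$ matrices of $2m\times2m$ blocks, and let $\mathcal J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:entry}
Let the entries of the $X_i$ be independent and centred, with $\E|\sqrt nX_{i,ab}|^j\le C_j$ for all $j$. With very high probability the following holds for all $z\in\mathcal N$. If $T(z)\le3n^\epsilon$, then
\begin{equation}\label{entry}
\max_{a,b}\|\cG_{ab}(z)-\delta_{ab}\mathcal J\|\le n^{-1/4+C\epsilon}.
\end{equation}
\end{lemma}

\begin{proof}
A superscript $(a)$ indicates that the $a$-th block row and column are removed. We have $2T=\eta\operatorname{Im}\Tr\cG$, so by interlacing $T$ changes by $O(1)$ under this operation. Schur's formula reads
\[
(\cG_{aa})^{-1}=\cH_{aa}-\ii\eta-\sum_{b,c\ne a}\cH_{ab}\cG^{(a)}_{bc}\cH_{ca},
\]
and $\cH_{aa}-\mathcal J\prec n^{-1/2}$.

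We use the standard large deviation bounds for forms in independent variables \cite{BK}. A linear form in the entries of row and column $a$ is $\prec n^{-1/2}$ times the $\ell^2$ norm of its coefficients. A quadratic form differs from its mean by $\prec n^{-1}$ times the Hilbert--Schmidt norm of its coefficients. Here this norm is at most $C\|\cG^{(a)}\|_2=C(2T^{(a)})^{1/2}/\eta\le n^{3/4+C\epsilon}$.

The entries $X_{i,ab}$ and $X_{j,ba}$ are independent for $a\ne b$. So the mean of the quadratic form involves only the two diagonal $m\times m$ blocks of each $\cG^{(a)}_{bb}$. These blocks are $\ii$ times positive matrices, with total trace $2T^{(a)}/\eta$. The mean is therefore $O(T^{(a)}/n\eta)\le n^{-1/4+C\epsilon}$. This proves \eqref{entry} for $a=b$, and likewise for $\cG^{(a)}_{bb}$.

For $a\ne b$ we have $\cG_{ab}=-\cG_{aa}\sum_{c\neq a}\cH_{ac}\cG^{(a)}_{cb}$. By the Ward identity,
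\[
\|\cG_{ab}\|^2\prec\frac1n\sum_c\|\cG^{(a)}_{cb}\|_2^2=\frac{\Tr\operatorname{Im}\cG^{(a)}_{bb}}{n\eta}\le n^{-1/2+C\epsilon}.\qedhere
\]
\end{proof}

\subsection{Replacement of the entries}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to one on $[0,1]$ and zero on $[2,\infty)$. For $s\in\{0,1\}$ put
\[
F:=\chi(\cA)\,e^{-s\wt\xi(g)}\in[0,1].
\]
We claim that
\begin{equation}\label{swap}
|\E F-\E^{\mathrm{Gin}}F|\le n^{-1/4+C\epsilon}.
\end{equation}
For $s=0$, this and Lemma~\ref{lem:count} show that $\chi(\cA)\to1$ in probability for the given ensemble. The case $s=1$ and the first part of Lemma~\ref{lem:count} then prove Theorem~\ref{thm:gft}.

To prove \eqref{swap} we replace the entries by Gaussian ones, one at a time. Consider the step at which $x=X_{i,ab}$ is replaced, and regard everything as a function of $x$. Put $\vartheta=n^{-1/4}$ if $a\ne b$, and $\vartheta=1$ if $a=b$. Assume that the conclusion of Lemma~\ref{lem:entry} holds for the tuple with $x=0$. This event has very high probability and does not depend on $x$. We show that on this event
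\begin{equation}\label{dF}
|\nabla_x^jF|\le n^{C\epsilon}\vartheta^j,\qquad j=1,2,3,\quad|x|\le n^{-1/2+\epsilon}.
\end{equation}

We may assume that $\cA\le2$ at the given $x$. Then $T\le2n^\epsilon$ on $\mathcal N$. Setting $x=0$ is a perturbation of bounded rank, so it changes $T$ by $O(1)$. Hence \eqref{entry} holds on $\mathcal N$ at $x=0$. By Lipschitz continuity and a resolvent expansion, it holds on all squares at the given $x$.

Differentiation in $x$ or $\bar x$ inserts into $\cG$ a bounded matrix, supported on the block $(a,b)$ of $M$ or on the block $(b,a)$ of $M^*$. Between two consecutive insertions there is an entry of $\cG_{ab}$ or $\cG_{ba}$, or an entry of a diagonal $m\times m$ block of $\cG_{aa}$ or $\cG_{bb}$. All of these are at most $n^{C\epsilon}\vartheta$. Therefore
\[
|\nabla_x^j\log\det(MM^*+\eta^2)|\le n^{C\epsilon}\vartheta^j .
\]
The operator $K$ is a corner of $-\ii\eta\cG$. For a coordinate vector $e$, the Ward identity gives $\eta\|\cG e\|^2=\operatorname{Im}\cG_{ee}\le n^{-1/4+C\epsilon}$. So $\nabla_x^jK$ has trace norm at most $n^{C\epsilon}\vartheta^j$. Write $\Psi(K)=\int\widehat\Psi(t)e^{\ii tK}\dd t$ and use Duhamel's formula. Together with \eqref{Phi}, this gives on all squares
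\begin{equation}\label{dT}
|\nabla_x^jT|+|\nabla_x^j\Phi|\le n^{C\epsilon}\vartheta^j .
\end{equation}

For $y\ge0$ and $l\le3$ we have $y^{J-l}\le n^{3\epsilon}y^J+n^{-\epsilon(J-3)}$. Hence
\[
|\nabla_x^j\cA_1|\le n^{C\epsilon}\vartheta^j(\cA_1+n^{-10}),\qquad|\nabla_x^j\Xi_Q|\le n^{C\epsilon}\vartheta^j(\Xi_Q+n^{-10}).
\]
Moreover, $|\theta^{(l)}(y)|(y+n^{-10})^l\le C(\theta(y)+n^{-10})$ for $1\le l\le3$. Summing over $Q$ and using $\cA\le2$, we get $|\nabla_x^j\cA_1|+|\nabla_x^j\cA_2|\le n^{C\epsilon}\vartheta^j$.

It remains to differentiate $\wt\xi(g)$; the same argument applies to $\wt\xi(g^+)$. Let $\chi_0$ be a smooth function that equals one near the squares that are bad at the given $x$. We choose it to vanish at distance $r$ from them and to satisfy $|\nabla^l\chi_0|\le Cr^{-l}$. On $\supp(g(1-\chi_0))$ we have $T<1/10$, and this persists for nearby $x$. So $\Phi$ is harmonic near this set, and for all nearby $x$
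\[
\wt\xi(g)=\frac1{2\pi}\int\Phi\,\Delta(g\chi_0)\,\dd^2z .
\]
There are at most $4n^{\epsilon/2}$ bad squares, so $\int|\Delta(g\chi_0)|\le Cn^{\epsilon/2}$. Now \eqref{dT} gives $|\nabla_x^j\wt\xi(g)|\le n^{C\epsilon}\vartheta^j$. This proves \eqref{dF}.

Expand $F$ to second order at $x=0$. The first two moments of $x$ agree in the two ensembles, and $|x|\le n^{-1/2+\epsilon}$ with very high probability. So each replacement changes $\E F$ by at most $n^{-3/2+C\epsilon}\vartheta^3$. There are at most $dn^2$ steps with $\vartheta=n^{-1/4}$, and $dn$ steps with $\vartheta=1$. Summing gives \eqref{swap}. \qed

\appendix

\section{Technical results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
(a) Near $\cK_1$ the eigenvalue $\Lambda$ is simple, so the product $D'$ of the other factors of $D(z,z)$ does not vanish. It is positive because $D(z,z)^{-1}=\sum h_k>0$ when $\Lambda<1$. The remaining claims follow by compactness and Cramer's rule.

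(b) For $z\in\mathcal C$ we have $D(z,z)=0$, so $\wt D$ is continuous on $\cU\times\mathcal C$. Near the diagonal, $\cT_{w,z}$ has a simple eigenvalue $\Lambda(w,z)$ close to one. It is holomorphic in $w$ and $\bar z$, and $\Lambda(z,z)=\Lambda(z)$. Thus $\wt D(z,z)=-D'(z)\partial\Lambda(z)\ne0$. By compactness it suffices to show that $D(w,z)\ne0$ for distinct $w,z\in\cK_1$.

The argument is the usual one for matrix product states; see \cite{FNW}. Write $A=A(w)$ and $B=A(z)$. After two similarities we may assume $\sum A_iA_i^*=\sum B_iB_i^*=1$. If $W=\sum A_iWB_i^*$, then
\[
\sum_i(A_iW-WB_i)(A_iW-WB_i)^*=\cT_w(WW^*)-WW^* .
\]
The right side is orthogonal to $L_w>0$, so $A_iW=WB_i$ for all $i$. By Schur's lemma, $W$ is zero or invertible. Assumption~\ref{ass:pencil} excludes the second case.

(c) We have $D(w,z)=(w-z)\wt D(w,z^\circ)+O(n^{-1/2}\log n)$. This gives the second claim, and reduces the first to $|D(w,z)|\ge cn^{-1/2}$ for $w$ close to $z$. There $|D(w,z)|\asymp|1-\Lambda(w,z)|$. By Cauchy--Schwarz, $|\Lambda(w,z)|\le\sqrt{\Lambda(w)\Lambda(z)}\le1-n^{-1/2}$.
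\end{proof}

Part (b) of the next lemma is a case of the correspondence between irreducible polynomials and irreducible pencils in \cite{HKV}; we include a short proof. We use two classical facts.
\begin{itemize}
\item Every right ideal of $\C\langle x\rangle$ is a free module \cite{Cohn}.
\item A nonzero polynomial takes an invertible value on $k\times k$ matrices for all large $k$. This follows from Amitsur's theorem on generic matrices \cite{Rowen}.
\end{itemize}

\begin{lemma}\label{lem:lin}
The pencil \eqref{lin} has the following properties.
\begin{itemize}
\item[(a)] $\det(z-p(X))=(z-p(0))^n\det M(z)$ for all $n\times n$ matrices $X_i$.
\item[(b)] If $p-z$ is irreducible, then $A(z)$ is irreducible.
\item[(c)] If $z\ne w$, then $A(z)$ and $A(w)$ are not similar.
\item[(d)] The set $\mathcal S_p$ is compact and contains $p(0)$ in its interior.
\end{itemize}
\end{lemma}

\begin{proof}
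We may assume $p(0)=0$.

(a) Let $\mathrm{ev}$ be the functional $h\mapsto h(0)$ on $\cV$. Then $A_i=\partial_i+z^{-1}(\partial_ip)\,\mathrm{ev}$, and $\sum X_i\otimes\partial_i$ is nilpotent. By Sylvester's identity, $\det M$ is the determinant of
\[
1-z^{-1}(1\otimes\mathrm{ev})\Big(1-\sum_jX_j\otimes\partial_j\Big)^{-1}\sum_iX_i\otimes\partial_ip=1-z^{-1}p(X).
\]

(b) Put $f=1-p/z$. The definition of $A_i$ says that
\begin{equation}\label{star}
h=h(0)f+\sum_i(A_ih)x_i,\qquad\text{and hence}\qquad\partial_i(f^{-1}h)=f^{-1}A_ih
\end{equation}
as formal power series. Let $\cW\ne0$ be an invariant subspace, and let $I$ be the right ideal that it generates.

Some $h\in\cW$ has $h(0)\ne0$. Otherwise $\cW$ would be invariant under the $\partial_i$, and would contain a nonzero constant. By \eqref{star}, $f\in I$ and $I=\C f+\sum_iIx_i$. So the free module $I$ has rank one, and $I=f_1\C\langle x\rangle$ for a left factor $f_1$ of $f$. The elements of $\cW$ have degree less than $\deg f$, and so has $f_1$. As $f$ is irreducible, $f_1$ is constant.

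Thus $1=\sum_jh_ja_j$ with $h_j\in\cW$ and polynomials $a_j$. Multiply by $f^{-1}$ on the left and apply the $\partial_i$ more than $\max\deg a_j$ times. By \eqref{star}, this shows that $A_u1\in\cW$ for all long words $u$. We have $A_i1=\partial_ip/z$ and $A_i(h-h(0))=\partial_ih$. So the vector $1$ is cyclic, and $\sum_iA_i\cV=\cV$. For large $k$ it follows that $\cV=\sum_{|u|=k}A_u\cV\subset\cW$.

(c) Similarity would give $\det(1-p(X)/z)=\det(1-p(X)/w)$ for all $X$. Choose $k\times k$ matrices at which the top degree part of $p$ is invertible. Replace $X$ by $sX$ and compare the leading coefficients in $s$. This gives $z^k=w^k$ for all large $k$, so $z=w$.

(d) The function $\Lambda$ is continuous, and it tends to zero at infinity because the $\partial_i$ are jointly nilpotent. Suppose that $\Lambda(z)<1$ and $\sum X_i^*X_i\le1$. By Cauchy--Schwarz,
\[
\Big\|\Big(\sum_iX_i\otimes A_i(z)\Big)^k\Big\|^2\le\Big\|\sum_{|u|=k}A_uA_u^*\Big\|\to0 .
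\]
By (a), all eigenvalues of $p(X)$ therefore lie in $\mathcal S_p$ for such $X$. Choose such an $X$ at which the top degree part of $p$ is invertible. The polynomial $s\mapsto\det p(sX)$ is nonzero and vanishes at $s=0$. By Rouch\'e's theorem, for every small $z$ there is $|s|<1$ with $\det(z-p(sX))=0$. Hence $z\in\mathcal S_p$.
\end{proof}

\end{document}
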